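\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\def\X{\mathcal{X}}
\def\Y{\mathcal{Y}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\eps{\varepsilon}

\begin{document}
\title{Finitary isomorphism of $\psi$-mixing processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
An isomorphism of two stationary processes is finitary if, in both directions, every output letter is determined by finitely many input letters. Entropy is known to be a complete invariant for finitary isomorphism of i.i.d.\ processes, mixing finite Markov chains and finitely dependent processes. All of these possess some exact independence. We prove that entropy is a complete invariant for all $\psi$-mixing processes whose letters have finite entropy, with no assumption on the rate of mixing. The proof places common regeneration times for the two processes on occurrences of special blocks, called barriers, and reads the coins of the splitting method from holes inside the barriers. It follows that hidden Markov models with a mixing finite regime, Gibbs measures of H\"older potentials and the continued fraction process are finitarily isomorphic to i.i.d.\ processes. As an application, volume-preserving $C^2$ Anosov diffeomorphisms of equal entropy are topologically conjugate after null sets are removed.
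\end{abstract}

\section{Introduction and preliminaries}
\subsection{Introduction}
Let $X=\{X_i\}_{i\in\Z}$ be a stationary process with values in a finite or countable set. By Ornstein's theorem \cite{O}, i.i.d.\ processes of equal entropy are isomorphic. The same holds for weak Bernoulli processes \cite{FO}, which include mixing Markov chains, their functions, and Gibbs measures of H\"older potentials. These isomorphisms are merely measurable, so one output letter may depend on the whole input. An isomorphism is \emph{finitary} if, almost surely and in both directions, each output letter is known after reading finitely many input letters. We call $X$ \emph{finitarily Bernoulli} if it is finitarily isomorphic to an i.i.d.\ process. The problem is to decide which processes have this property.

Keane and Smorodinsky proved that i.i.d.\ processes of equal entropy are finitarily isomorphic \cite{KS2} and that mixing finite Markov chains are finitarily Bernoulli \cite{KS3}. Rudolph gave an abstract characterization \cite{R1} and verified it for countable mixing Markov chains of finite entropy with exponentially decaying return times \cite{R2}. Smorodinsky treated finitely dependent processes \cite{S}, and Meyerovitch and Spinka extended his theorem to countable alphabets \cite{MS}. The weak Bernoulli property is not sufficient, by an example of Smorodinsky (see \cite{KoSo}). It was conjectured that every finitary factor of an i.i.d.\ process is finitarily Bernoulli \cite{R1,S}, but Gabor found a counterexample \cite{G}. The question of which natural conditions do suffice is raised in \cite[Section 8]{MS}.

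The classes just listed have exact independence, either across a renewal state or across a gap. A hidden Markov model or a Gibbs measure in general has neither. Such processes regenerate once auxiliary randomness is added, and they are finitary factors of i.i.d.\ processes \cite{La,CFF}. By \cite[Th.~1.2]{MS} they therefore become finitarily Bernoulli when joined with a suitable process of arbitrarily small entropy. To our knowledge it has remained open whether they are finitarily Bernoulli themselves. We show that they are, and that their particular structure plays no role: \emph{any two $\psi$-mixing processes of equal entropy, whose letters have finite entropy, are finitarily isomorphic.}

The idea comes from the work of Lember and Sova on Viterbi decoding \cite{LS}. There a \emph{barrier} is a block of observations which cuts an optimization problem in two, whatever surrounds it. The splitting method \cite{AN,N} is then used to put regeneration times on occurrences of barriers. We do the same for a coupling problem. The new difficulty is that splitting tosses outside coins, which an isomorphism may not do. Our barriers therefore contain holes whose letters are ignored by the part of the code already built, and the coins are read from these holes. Several other devices are borrowed. Coding alternately in the two directions, erasing a few letters to create an entropy gap, and the marriage argument are due to Keane and Smorodinsky \cite{KS1,KS2}. Leaving unread gaps at markers comes from the finitely dependent case \cite{S}.

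Subsection \ref{sec:psi} fixes the setting. Barriers are constructed in Subsection \ref{sec:bar}, and the partial codes that they cut are defined in Subsection \ref{sec:rules}. Section \ref{sec:main} contains the main theorem and its proof. Section \ref{sec:ex} treats hidden and pairwise Markov models, Gibbs measures and continued fractions, and Section \ref{sec:anosov} gives an application to smooth dynamics.

\subsection{$\psi$-mixing processes}\label{sec:psi}
Let $X$ and $Y$ be stationary processes with values in finite or countable discrete sets $\X$ and $\Y$. Sequence spaces carry the product topology. We write $x_I$ for the restriction of $x$ to $I\subset\Z$. All intervals are integer intervals, and $J^g$ is the interval $J$ with $g$ sites added on each side. The notation $b=e^{\pm\eta}b'$ means $e^{-\eta}b'\le b\le e^{\eta}b'$; for laws it is meant pointwise. Shannon entropy is denoted by $H$, and $h(X)=\lim_n H(X_{[1,n]})/n$.

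\begin{definition}
The processes $X$ and $Y$ are \emph{finitarily isomorphic} if there is a homeomorphism between shift-invariant sets of full measure in $\X^\Z$ and $\Y^\Z$ which commutes with the shift and takes the law of $X$ to the law of $Y$.
\end{definition}

The process $X$ is \emph{$\psi$-mixing} if
\[
\psi(g)=\sup\left|\frac{P(E\cap F)}{P(E)P(F)}-1\right|\longrightarrow0\qquad(g\to\infty),
\]
where the supremum is over events $E\in\sigma(X_i: i\le0)$ and $F\in\sigma(X_i: i>g)$ of positive probability. Until the end of Section \ref{sec:main} we assume the following.
\begin{description}
\item[(A1)] Both $X$ and $Y$ are $\psi$-mixing.
\item[(A2)] $H(X_0)<\infty$ and $H(Y_0)<\infty$.
\item[(A3)] $h(X)=h(Y)=:h$.
\end{description}
Definitions and lemmas stated for $X$ apply to $Y$ as well. From now on $\psi(g)$ is the larger of the two coefficients, and $\kappa(g)=-3\ln(1-\psi(g))$, with $\kappa(g)=\infty$ if $\psi(g)\ge1$.

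A \emph{weight} is a bounded function $W:\X^\Z\to[0,\infty)$ which depends on finitely many coordinates and has $\E W(X)>0$. Let $P_W$ be the measure with density $W(X)/\E W(X)$. The weight is \emph{$\delta$-regular on $I$} if $W(x')\le e^\delta W(x)$ whenever $x$ and $x'$ differ at a single site and that site is in $I$. A weight that is regular on $I$ may thus include any conditioning on finitely many letters outside $I$.

\begin{lemma}\label{lem:mix}
Let $J$ be a finite interval and $E\in\sigma(X_J)$. Suppose that $W(x')\le e^\eta W(x)$ whenever $x$ and $x'$ agree off $J^g$. Then, $P_W$-almost surely,
\[
P_W(E\mid X_{\Z\setminus J^g})=e^{\pm(\kappa(g)+\eta)}P(E).
\]
If $W$ is $\delta$-regular on $J^g$, one can take $\eta=\delta|J^g|$.
\end{lemma}
\begin{proof}
Let $F^-$ and $F^+$ be cylinder events to the left and to the right of $J^g$. Apply the definition of $\psi(g)$ twice to $P(F^-\cap E\cap F^+)$ and once to $P(F^-\cap F^+)$. This gives the claim for $W=1$. Once the letters off $J^g$ are fixed, reweighting by $W$ changes probabilities by a factor $e^{\pm\eta}$.
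\end{proof}

Suppose that $X_0$ is not constant, and take $g$ with $e^{\kappa(g)}\max_bP(X_0=b)<1$. Divide an interval into pieces of length $2g+1$ and apply Lemma \ref{lem:mix} to their central letters. We obtain $c>0$ such that, for all sufficiently long intervals $J$ and all words $x$,
\begin{equation}\label{atoms}
P(X_J=x\mid X_{\Z\setminus J})\le e^{-c|J|}\quad\text{a.s.}
\end{equation}
In particular $h(X)>0$. So if $h=0$, both processes are constant and there is nothing to prove. We assume $h>0$ and use the same $c$ for $X$ and $Y$.

\subsection{Barriers}\label{sec:bar}
By \eqref{atoms}, for large $s$ and $1\le d\le 2s/3$, the word $X_{[1,s]}$ has period $d$ with probability at most $e^{-cs/3}$. We also use the Shannon--McMillan--Breiman theorem \cite{Ch}: for an ergodic process with $H(X_0)<\infty$, the probability of the word $X_{[1,n]}$ is almost surely $e^{-nh(X)+o(n)}$. Hence, for every large $s$, there are words $u\in\X^s$ and $u'\in\Y^s$ with no period $d\le2s/3$, whose probabilities $p$ and $p'$ are both $e^{\pm cs/20}e^{-hs}$. Put
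\[
a=\lfloor s/3\rfloor,\qquad \theta=e^{-ca},\qquad \Lambda=\bigl(4\max\{p/p',p'/p\}\bigr)^3\le64e^{3cs/10}.
\]
We fix $s$ so large that \eqref{atoms} holds for $|J|\ge a$ and
\begin{equation}\label{choice}
e^{\kappa(a)}\le5/4,\qquad\theta\Lambda<1.
\end{equation}
Note that $p\le\theta<1/64$. Prescribe $r$ places for $u$, any two separated by at least $a$ sites. By Lemma \ref{lem:mix},
\begin{equation}\label{copies}
(p/2)^r\le P(u\text{ occurs at all $r$ places})\le(2p)^r.
\end{equation}

\begin{definition}
A \emph{hole} of $x\in\X^\Z$ is an interval of length $a$ which is immediately preceded and immediately followed by an occurrence of $u$. A \emph{barrier of order $m\ge1$} is an interval of length $\ell_m=s+m(s+a)$ made of $m+1$ occurrences of $u$ alternating with $m$ holes. The holes of such barriers are called \emph{$m$-holes}. The sequence $\pi_mx$ is obtained from $x$ by replacing every letter in an $m$-hole by a new symbol $*$.
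\end{definition}

For sequences in $\Y^\Z$ we use $u'$ in place of $u$. If $k\ge m$, a barrier of order $k$ is a union of barriers of order $m$, so $k$-holes are $m$-holes. For a word $x$ on a finite interval, let
\[
\widehat x=\cdots u\,z\,u\,z\,u\;x\;u\,z\,u\,z\,u\cdots
\]
be its extension by two infinite barriers, where $z$ is a fixed word of length $a$.

\begin{lemma}\label{lem:holes}
\begin{enumerate}[label=(\roman*)]
\item No occurrence of $u$ meets a hole, and distinct holes are disjoint.
\item Changing letters inside holes does not change the set of occurrences of $u$, nor therefore the holes and barriers.
\item Suppose that $x$ has barriers of order $m$ immediately before and after a finite interval $J$. Then $x$ and $\widehat{x_J}$ have the same barriers of order $m$ meeting $J$. In particular, $\pi_mx$ and $\pi_m\widehat{x_J}$ agree on $J$.
\end{enumerate}
\end{lemma}
\begin{proof}
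(i) An occurrence meeting a hole is shifted from the two adjacent occurrences by positive amounts with sum $s+a\le4s/3$. The smaller amount would be a period of $u$ not exceeding $2s/3$. If two distinct holes met, the occurrence preceding the later one would meet the earlier one.

(ii) By (i), old occurrences survive. So the holes remain holes, and by (i) every occurrence in the new sequence avoids the changed letters.

(iii) A barrier of order $m$ meeting $J$ lies in the union of $J$ and the two given barriers. There the two sequences differ only inside common holes, which occurrences of $u$ avoid.
\end{proof}

\paragraph{Randomness in the holes}
The \emph{coin word} of a barrier of order $k\ge3$ is the content of all its holes except the first and the last. Let $\rho_k$ be the conditional law of the content of the holes of a fixed interval, given that this interval is a barrier of order $k-2$. By \eqref{atoms}, applied to one hole at a time, all atoms of $\rho_k$ are at most $\theta^{k-2}$.

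\begin{lemma}\label{lem:coin}
Let $B$ be an interval of length $\ell_k$ and let $W$ be $\delta$-regular on $B$, where $\delta\ell_k\le1/10$. On the event that $B$ is a barrier, the conditional law under $P_W$ of its coin word, given all letters outside its $k$ holes, lies between $\rho_k/2$ and $2\rho_k$.
\end{lemma}
\begin{proof}
Let $J$ be the interval between the first and the last hole. We are conditioning on the letters off $J^a$ and on the event that $J$ is a barrier. Apply Lemma \ref{lem:mix} to the numerator and the denominator of the conditional probability. The error factor is at most $e^{2(\kappa(a)+1/10)}<2$.
\end{proof}

The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:ent}
For every $m$ the process $\pi_mX$ is ergodic, its letters have finite entropy, and $h(\pi_mX)<h$. Moreover, $h(\pi_mX)\to h$ as $m\to\infty$.
\end{lemma}

\subsection{Coding rules}\label{sec:rules}
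We build the isomorphism from local implications. We say that $y$ \emph{agrees with} $w\in(\Y\cup\{*\})^K$ if $y_i=w_i$ whenever $w_i\ne*$.

\begin{definition}
A \emph{rule from $X$ to $Y$} consists of a finite interval $K$ (the window), words $v\in\X^K$ and $w\in(\Y\cup\{*\})^K$, and an integer $m\ge1$ (the order), such that
\begin{equation}\label{blind}
\text{if $y\in\Y^\Z$ agrees with $w$, then no site $i$ with $w_i\neq*$ lies in an $m$-hole of $y$.}
\end{equation}
The rule \emph{fires} in $x\in\X^\Z$ if $x_K=v$ and no barrier of order $m$ in $x$ meets $K$. It then \emph{prescribes} the letter $w_i$ at each site $i$ with $w_i\ne*$. A pair $(x,y)$ \emph{obeys} the rule if the rule does not fire in $x$ or $y$ agrees with $w$.
\end{definition}

Rules from $Y$ to $X$ are defined symmetrically. A \emph{system} is a translation-invariant family of rules, in either direction, whose orders are bounded. Given a system, words $x\in\X^I$ and $y\in\Y^I$ on a finite interval $I$ are \emph{compatible} if $(\widehat x,\widehat y)$ obeys all rules whose windows lie in $I$. The following lemma says that compatibility ignores the holes of long barriers and is cut by common barriers.

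\begin{lemma}\label{lem:glue}
Let all rules of the system have order at most $m$, and let $x\in\X^I$, $y\in\Y^I$.
\begin{enumerate}[label=(\roman*)]
\item Whether $x$ and $y$ are compatible depends only on $(\pi_m\widehat x)_I$ and $(\pi_m\widehat y)_I$.
\item Let $B_1,\dots,B_r\subset I$ be disjoint intervals, each a barrier of order at least $m$ in both $x$ and $y$. If $x_J$ and $y_J$ are compatible for every component $J$ of $I\setminus\bigcup_iB_i$, then $x$ and $y$ are compatible.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Change letters in $m$-holes of $\widehat x$. The barriers stay the same. The window of a firing rule contains no changed letter, so the rule still fires. If $\widehat x$ agreed with the word $w$ of a rule from $Y$ to $X$, it still does by \eqref{blind}. The same applies to $\widehat y$.

(ii) Suppose that a rule with window $K\subset I$ fires in $\widehat x$. Then $K$ meets no $B_i$, so it lies in a component $J$. By Lemma \ref{lem:holes}(iii) the rule fires in $\widehat{x_J}$, and so $y_J$ agrees with $w$. Rules in the other direction are treated alike.
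\end{proof}

\begin{definition}
A system is \emph{$\delta$-feasible} if the following holds for every finite interval $I$ and all weights $W$ for $X$ and $V$ for $Y$ that are $\delta$-regular on $I$: the law of $X_I$ under $P_W$ and the law of $Y_I$ under $P_V$ have a \emph{compatible coupling}, that is, a coupling supported on compatible pairs. A system is \emph{feasible} if it is $\delta$-feasible for some $\delta>0$.
\end{definition}

\section{Finitary isomorphism}\label{sec:main}
\begin{theorem}\label{main}
If (A1)--(A3) hold, then $X$ and $Y$ are finitarily isomorphic. In particular, every $\psi$-mixing process with $H(X_0)<\infty$ is finitarily Bernoulli.
\end{theorem}

The theorem follows by iterating the next proposition. Let $\beta_m$ be the probability that the origin lies in an $m$-hole of $Y$. By \eqref{copies}, $\beta_m>0$ and $\beta_m\to0$.

\begin{prop}\label{step}
Consider a feasible system whose rules have order at most $m$. One can add rules from $X$ to $Y$ so that the enlarged system is feasible and the following event has probability at least $10^{-7}$: the origin lies in an interval $J$ with $|J|\ge m$, in which a rule firing in $X$ prescribes all but at most $2\beta_m|J|$ letters.
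\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
The empty system is feasible. Starting from it, apply Proposition \ref{step} repeatedly with $m\to\infty$, exchanging the roles of $X$ and $Y$ each time. Let $\mathcal R$ be the countable family of all rules so obtained.

Finitely many rules of $\mathcal R$ belong to one feasible system, and whether they are obeyed depends only on the letters in some finite interval $I$. Feasibility with $W=V=1$ thus gives a coupling of $X$ and $Y$ which obeys them almost surely. The set of all couplings of $X$ and $Y$ is weakly compact, and those obeying a given rule form a closed subset. So some coupling $\lambda$ obeys all of $\mathcal R$ almost surely.

Let $G$ be the set of sites at which some rule firing in $X$ prescribes a letter. The process $X$ is ergodic. Hence, almost surely, the proportion of $G$ in intervals containing the origin tends to $P(0\in G)$ as their length grows. With probability at least $10^{-7}$, the event in Proposition \ref{step} occurs at infinitely many of the steps from $X$ to $Y$. Along the corresponding intervals the proportion tends to $1$. Therefore $G=\Z$ almost surely.

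Let $\Phi(x)$ be the sequence of prescribed letters, defined when exactly one letter is prescribed at each site. The map $\Phi$ commutes with the shift. It is continuous on its domain, because the firing of a rule depends on finitely many letters. Under $\lambda$ we have $Y=\Phi(X)$ almost surely. In the same way $X=\Psi(Y)$ almost surely for a map $\Psi$ with the same properties. Thus $\Phi$ is the required homeomorphism from $\{x:\Psi(\Phi(x))=x\}$ onto $\{y:\Phi(\Psi(y))=y\}$. For the last assertion take $Y$ i.i.d.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Let the given system be $\delta$-feasible. Throughout the proof, ``compatible'' refers to this system. By Lemma \ref{lem:ent} and (A3) we can fix $j\ge m$ and numbers $h_1,h_2$ with
\[
h(\pi_mY)<h_1<h_2<h(\pi_jX).
\]
Everything else depends on a large integer $k>\max\{j,a,2\}$. The symbol $o(1)$ refers to $k\to\infty$ and is uniform in all intervals, weights and conditionings below.

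\medskip\noindent\emph{Markers.}
A \emph{marker at $t$} consists of three barriers of order $k$. The first begins at $t$. The second is separated from the first by $a+1$ sites. The third is separated from the second by $k$ sites, called the \emph{gap} of the marker. The separating letters are arbitrary. A marker has length $L=3\ell_k+a+1+k=O(k)$. Let $M_t$ be the indicator of a marker at $t$, and put $q=\E M_0(X)$, $q'=\E M_0(Y)$. By \eqref{copies}, $q/q'\le\Lambda^{k+1}$. Set
\[
\eps=100\,\theta^{k-2},\qquad\eps'=2\eps q/q',\qquad N=\Bigl\lfloor\frac1{48\eps q}\Bigr\rfloor,\qquad\delta'=N^{-2}.
\]
By \eqref{choice}, the numbers $\eps$, $\eps'$ and $1/N$ tend to zero exponentially fast in $k$.

The \emph{coin holes} and the coin word of a marker are the holes and the coin word of its first barrier. Distinct markers have disjoint coin holes. Indeed, if the first barrier of a later marker shared a hole with that of the marker at $t$, it would contain an occurrence of $u$ beginning at $t+\ell_k+a$. Another occurrence begins one site later, so $u$ would have period $1$.

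The atoms of $\rho_k$ are at most $\eps/100$. We can therefore choose sets of coin words $A_2\subset A_1$ with
\begin{equation}\label{coinsets}
\eps/7\le\rho_k(A_2)\le\eps/6,\qquad2\eps\le\rho_k(A_1)\le3\eps.
\end{equation}

\medskip\noindent\emph{Reference laws.}
Let $N\le n\le2N$ and $t'=t+L+n$. The objects below are chosen for $t=0$ and then translated. For markers at $t$ and $t'$, let $J=[t+L,t')$ be the interval between the markers and $\widetilde J\supset J$ the interval between their gaps. Three of the six barriers lie in $\widetilde J$; let $C$ be the event that these three are present. Let $\mu_n^\circ$ be the law of $X_J$ given $C$, and define $\nu_n^\circ$ likewise for $Y$. Put
\[
J_0=[t+L+k,\;t'-L-k],\qquad S=\sum_{i\in J_0}M_i.
\]
The markers counted by $S$ lie in $J$ together with $k$ sites on each side. So Lemma \ref{lem:mix} gives
\begin{equation}\label{meanS}
\eps\int S\,d\mu_n^\circ\le\tfrac1{24}+o(1),\qquad\eps'\int S\,d\nu_n^\circ\le\tfrac1{12}+o(1).
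\end{equation}
Define probability laws
\[
\mu_n=(1-\eps)^S\mu_n^\circ/Z,\qquad\nu_n=(1-\eps')^S\nu_n^\circ/Z'.
\]
By \eqref{meanS} the normalizing constants $Z,Z'$ lie in $[3/4,1]$. Changing one letter changes $S$ by at most $L$. Hence $\mu_n$ and $\nu_n$ come from weights that are $o(1)$-regular on $J$, and they have a compatible coupling.

\medskip\noindent\emph{Construction of the decoder.}
For words $x,y$ on $J$ write $\bar x=(\pi_k\widehat x)_J$ and $\bar y=(\pi_m\widehat y)_J$. By Lemma \ref{lem:holes}(ii), $\bar x$ determines $(\pi_j\widehat x)_J$ and $(\pi_m\widehat x)_J$. In particular, compatibility depends only on $(\bar x,\bar y)$.

Let $J^+$ be $J$ with $\ell_j$ sites added on each side. Write $C=C_1\cap C_2$, where $C_1$ says that the two added intervals are barriers and $C_2$ depends on letters off $(J^+)^a$. For any event $E$ depending on the letters in $J^+$, Lemma \ref{lem:mix} gives $P(E\mid C)\le2P(E)/P(C_1)$. By \eqref{copies}, $P(C_1)$ is bounded below independently of $k$. On $C$, Lemma \ref{lem:holes}(iii) identifies $(\pi_j\widehat x)_J$ with $(\pi_jX)_J$ and $\bar y$ with $(\pi_mY)_J$. The Shannon--McMillan--Breiman theorem for $\pi_jX$ and $\pi_mY$, and the ergodic theorem, now give two facts.
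\begin{enumerate}[label=(\alph*)]
\item There is a set $\mathcal G$ of at most $e^{h_1n}$ words, each with at most $2\beta_mn$ stars, such that $\nu_n(\bar y\in\mathcal G)=1-o(1)$.
\item Every set of at most $e^{h_1n}$ values of $\bar x$ has $\mu_n$-probability at most $o(1)+O(e^{(h_1-h_2)n})=o(1)$.
\end{enumerate}

Let $\gamma$ be the law of $(\bar x,\bar y)$ under a compatible coupling of $\mu_n$ and $\nu_n$. Let $\sigma$ be the restriction of $\gamma$ to a finite set of pairs with $\bar y\in\mathcal G$, of total mass $1-o(1)$. Among the nonnegative measures that have the marginals of $\sigma$ and are supported within its support, choose $\sigma'$ with minimal support. This support is a bipartite forest, since otherwise we could move mass around a cycle until an edge disappears. If $d$ values of $\bar x$ have at least two partners, counting edges gives $2d\le d+|\mathcal G|$, so $d\le e^{h_1n}$.

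Let $D_n$ be the set of those $\bar x$ which have exactly one partner $\varphi_n(\bar x)$ in $\sigma'$ and whose $\sigma'$-mass is at least $3/4$ of their $\gamma$-mass. By (b) and Markov's inequality,
\begin{equation}\label{Dn}
\mu_n(\bar x\in D_n)=1-o(1).
\end{equation}
Draw $(\bar x,\bar y)$ from $\gamma-\sigma+\sigma'$. Then draw $x$ from $\mu_n$ given $\bar x$ and, independently, $y$ from $\nu_n$ given $\bar y$. This is a compatible coupling $\lambda_n$ of $\mu_n$ and $\nu_n$, and
\begin{equation}\label{decoder}
\lambda_n\bigl(\bar y=\varphi_n(\bar x)\mid x\bigr)\ge3/4\quad\text{when }\bar x\in D_n.
\end{equation}

\medskip\noindent\emph{The new rules.}
Let $K=[t-L-k,\;t'+L+k)$. Call $v\in\X^K$ a \emph{trigger} if the following hold.
\begin{description}
\item[(T1)] It has markers at $t$ and $t'$, and their coin words are in $A_2$.
\item[(T2)] Every other marker at a position in $(t-L-k,t')$ has its coin word outside $A_1$.
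\item[(T3)] The word $x=v_J$ satisfies $\bar x\in D_n$.
\end{description}
To a trigger we attach the word $w$ which equals $\varphi_n(\bar x)$ on $J$, shows a barrier of order $m$ with starred holes immediately on each side of $J$, and has stars elsewhere.

Suppose that $y$ agrees with $w$. We have $\varphi_n(\bar x)=(\pi_m\widehat{y_0})_J$ for some word $y_0$, so Lemma \ref{lem:holes}(ii),(iii) give $(\pi_my)_J=\varphi_n(\bar x)$. The unstarred sites of $w$ outside $J$ lie in occurrences of $u'$. Thus \eqref{blind} holds for every order $m'\ge m$. We add the rules $(K,v,w,m')$ for all $t$, all $n\in[N,2N]$ and all triggers $v$. The order $m'$ is chosen next.

\medskip\noindent\emph{The new rules fire often.}
Markers at $t$ and $t'$ occur in $X$ with probability $(1+o(1))q^2$. Given that they do, $X_J$ has law $e^{\pm o(1)}\mu_n^\circ$, by Lemma \ref{lem:mix} for $\widetilde J$ and $g=k$. Let $R$ be the number of other markers at positions in $(t-L-k,t')$. Then $S\le R\le S+6L$. By \eqref{meanS}, the conditional probability that $R>1/(12\eps)$ is at most $1/2+o(1)$. Where $S\le1/(12\eps)$ we have $\mu_n^\circ\le\frac{12}{11}\mu_n$. Together with \eqref{Dn} this shows that the event
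\[
F=\{M_t=M_{t'}=1,\ R\le1/(12\eps),\ (\pi_kX)_J\in D_n\}
\]
has probability at least $q^2/3$.

Changing letters in coin holes does not affect $F$. Apply Lemma \ref{lem:coin} and \eqref{coinsets} to the markers at $t$ and $t'$, and then to each of the other $R$ markers. We get
\[
P(X_K\text{ is a trigger})\ge\frac{q^2}3\Bigl(\frac\eps{14}\Bigr)^2\Bigl(1-\frac{6\eps}{12\eps}\Bigr)=\frac{(\eps q)^2}{1176}.
\]
By \eqref{copies} we can fix $m'\ge m$ so large that, for each $n$, a barrier of order $m'$ meets $K$ with probability at most half of this bound. By (T1) and (T2), different triggers in one sequence have disjoint intervals $J$. The origin therefore lies in the interval $J$ of a firing new rule with probability at least
\[
\sum_{n=N}^{2N}n\,\frac{(\eps q)^2}{2352}\ge\frac{(N\eps q)^2}{2352}\ge\frac1{50^2\cdot2352}>10^{-7}.
\]
Since $\varphi_n$ takes values in $\mathcal G$ and $N\ge m$, the event in the proposition has the required probability.

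It remains to show that the enlarged system is $\delta'$-feasible. Fix a finite interval $I$ and weights $W,V$ that are $\delta'$-regular on $I$. From now on $X$ and $Y$ are considered under $P_W$ and $P_V$.

\medskip\noindent\emph{Construction of common regeneration times.}
We first allow outside coins. Let $\zeta=\{\zeta_i\}_{i\in I}$ be i.i.d.\ and independent of $X$, taking the values $0,1,2$ with probabilities $1-\eps$, $2\eps/3$, $\eps/3$. Test from left to right the sites $i$ with $[i-k,i+L+k)\subset I$. The test at $i$ succeeds if $M_i(X)=1$ and $\zeta_i\ne0$. After a success at $i$, skip all sites before $i+L+k$. Let $T$ be the set of successes.

Given the outcomes of the tests so far, $X$ is governed by the weight
\begin{equation}\label{post}
W\prod_{\text{successes }i}M_i\prod_{\text{failures }i}(1-\eps M_i).
\end{equation}
It is $(\delta'+2L\eps)$-regular on the part of $I$ outside the barriers of the successful markers. That part contains $[i-k,i+L+k)$ for the next tested site $i$. By Lemma \ref{lem:mix}, the next test succeeds with conditional probability $e^{\pm o(1)}\eps q$.

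Scan $Y$ in the same way, but let the test at $i$ succeed if $M_i(Y)=1$ and a fresh coin of probability $\eps_i$ shows heads. We choose $\eps_i$, as a function of the earlier outcomes, so that the conditional probability of success equals that for $X$ after the same outcomes. This is possible with $\eps_i\le\eps'$. Indeed, suppose that the earlier probabilities satisfy this bound. Then the analogue of \eqref{post} is $(\delta'+2L\eps')$-regular on $[i-k,i+L+k)$. So $M_i(Y)=1$ has conditional probability $e^{\pm o(1)}q'$, and $\eps_i=e^{\pm o(1)}\eps q/q'\le\eps'$.

The two sets of successes now have the same law. We draw one set $T$ from this law and couple the conditional laws given $T$.

\medskip\noindent\emph{Splitting between regeneration times.}
The barriers of the markers at $T$ are common to $X$ and $Y$. Removing them cuts $I$ into pieces. Call a piece lying between two consecutive markers a \emph{block}. We draw the letters of $X$ and $Y$ piece by piece, first on all blocks and then on the other pieces. Each time we couple the two conditional laws given $T$ and the letters already drawn in the respective process. By \eqref{post}, these laws come from weights that are $o(1)$-regular on the current piece. So a compatible coupling always exists. We use an arbitrary one, except on blocks of length $n\in[N,2N]$.

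Let $J$ be such a block, between $t,t'\in T$, and let $\mu$ and $\nu$ be the two conditional laws on $J$. All sites of $J_0$ are failures. The current weight for $X$ is therefore $\mathbf1_C(1-\eps)^SW'$, where $W'$ collects the remaining factors. The interval $\widetilde J^{\,k}$ consists of $\widetilde J$ and the two gaps, and no letter in it has been drawn. Changing its letters changes $W$ by a factor at most $e^{\delta'(2N+2L)}$. It also affects at most $3L$ factors $1-\eps M_i$ of $W'$, and nothing else. So $W'$ changes by a factor $e^{\pm o(1)}$. Lemma \ref{lem:mix} for $\widetilde J$, and the same argument for $Y$, give
\[
\mu=e^{\pm o(1)}\mu_n,\qquad\nu=e^{\pm o(1)}\,\frac1{Z''}\prod_{i\in J_0}(1-\eps_iM_i)\,\nu_n^\circ,
\]
with a normalizing constant $Z''\le1$. Hence $\mu_n=f\mu$ and $\nu_n=f'\nu$, where
\[
f=e^{\pm o(1)},\qquad f'=e^{\pm o(1)}\,\frac{Z''}{Z'}\prod_{i\in J_0}\frac{1-\eps'M_i}{1-\eps_iM_i}.
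\]
On words of probability zero we set the error factors equal to $1$. Both $f$ and $f'$ are at most $3/2$, and changing one letter changes them by a factor $e^{\pm o(1)}$. We can thus split
\[
\mu=\tfrac12\mu_n+\tfrac12(2-f)\mu,\qquad\nu=\tfrac12\nu_n+\tfrac12(2-f')\nu.
\]
Since $2-f$ and $2-f'$ are at least $1/2$, the residual laws $(2-f)\mu$ and $(2-f')\nu$ again come from weights that are $o(1)$-regular on $J$. They have a compatible coupling $\lambda'$, and we draw $(X_J,Y_J)$ from $\frac12(\lambda_n+\lambda')$.

Given $X_J=x$ with $\bar x\in D_n$, the event $\bar y=\varphi_n(\bar x)$ has probability at least $\frac12f(x)\cdot\frac34\ge\frac13$, by \eqref{decoder}. Given $T$, the coin $\zeta_t$ must equal $2$ with probability $1/3$, independently of $X$ and of the other coins. We can therefore draw $\zeta_t$ together with the block, independently of $X_J$, in such a way that
\begin{equation}\label{accept}
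\zeta_t=2\ \text{ and }\ \bar x\in D_n\quad\Longrightarrow\quad\bar y=\varphi_n(\bar x).
\end{equation}

When all pieces are done, draw the remaining letters and coins from their conditional laws. We obtain a coupling of $(X_I,\zeta)$ with $Y_I$ in which \eqref{accept} holds on all blocks of length in $[N,2N]$. By Lemma \ref{lem:glue}(ii), $X_I$ and $Y_I$ are compatible.

\medskip\noindent\emph{Reading the coins from the holes.}
For a word $x$ on $I$, let $\tau(x)$ be $x$ with stars in the coin holes of all markers contained in $I$. We claim that there is a second coupling $(X_I',\zeta)$ of the same two laws as in $(X_I,\zeta)$, in which $\zeta$ is independent of $\tau(X_I')$ and the coin word $\omega_i$ of each marker of $X_I'$ satisfies
\begin{equation}\label{visible}
\omega_i\in A_2\ \Longrightarrow\ \zeta_i=2,\qquad\omega_i\notin A_1\ \Longrightarrow\ \zeta_i=0.
\end{equation}
To construct it, draw $\tau(X_I')$ and then treat the markers one by one. Their coin holes are disjoint. So by Lemma \ref{lem:coin} and \eqref{coinsets}, given $\tau(X_I')$ and the earlier coin words, $\omega_i$ lies in $A_2$ with probability at most $\eps/3$ and in $A_1$ with probability at least $\eps$. Its conditional law can thus be coupled with the law of $\zeta_i$ so that \eqref{visible} holds. Finally, draw the remaining letters from their conditional law and the remaining coins independently. This proves the claim.

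The pairs $(\tau(X_I),\zeta)$ and $(\tau(X_I'),\zeta)$ have the same law, so we can glue the two couplings along them. Then $X_I'$ differs from $X_I$ only inside $k$-holes. By Lemma \ref{lem:glue}(i), $X_I'$ and $Y_I$ are compatible for the old system.

Suppose that a new rule with window $K\subset I$ fires in $\widehat{X_I'}$. The words $X_I$ and $X_I'$ have the same markers and, by Lemma \ref{lem:holes}, the same word $\bar x\in D_n$ on $J$. By (T1), (T2) and \eqref{visible}, $\zeta_t=\zeta_{t'}=2$, while $\zeta_i=0$ at all other markers in $(t-L-k,t')$. Hence $t$ is not skipped, and $t$ and $t'$ are consecutive points of $T$. So $Y_I$ has markers at $t$ and $t'$, and \eqref{accept} gives $\bar y=\varphi_n(\bar x)$. Thus $Y_I$ agrees with $w$. The coupling $(X_I',Y_I)$ shows that the enlarged system is $\delta'$-feasible.
\end{proof}

The proof gives no useful bound on the number of letters that must be read. In general this number cannot have finite mean in both directions, even for finite Markov chains \cite{P}. The case $H(X_0)=\infty$ is not covered.

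\section{Examples}\label{sec:ex}
\subsection{Hidden and pairwise Markov models}
Let $Z=\{Z_i\}_{i\in\Z}$ be a stationary Markov chain on a standard Borel space, with marginal law $\varpi$. In a pairwise Markov model \cite{LS}, $Z_i=(X_i,U_i)$ consists of an observation and a hidden regime.

\begin{cor}\label{cor:hmm}
Suppose that for some $r$ the $r$-step kernel of $Z$ has a density $p_r(z,z')$ with respect to $\varpi$, and $0<b\le p_r\le b'<\infty$. If $X_i=F(Z_i)$ takes countably many values and $H(X_0)<\infty$, then $X$ is finitarily Bernoulli.
\end{cor}
\begin{proof}
By the lower bound, the $n$-step kernel is within $(1-b)^{\lfloor n/r\rfloor}$ of $\varpi$ in total variation. Integrating $p_r$ against the difference gives $|p_{n+r}-1|\le b'(1-b)^{\lfloor n/r\rfloor}$ almost everywhere. By the Markov property $Z$ is $\psi$-mixing, and hence so is $X$.
\end{proof}

The hypothesis holds for every finite irreducible aperiodic chain. It also holds for every hidden Markov model whose regime is such a chain. Indeed, in that case $p_r((x,i),(x',j))=P(U_r=j\mid U_0=i)/P(U_0=j)$. No word of observations is required to reveal the hidden state.

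\subsection{Gibbs measures}
The Gibbs measure of a H\"older potential on a topologically mixing subshift of finite type is $\psi$-mixing \cite[proof of Prop.~1.14]{B}. Theorem \ref{main} thus gives a finitary version of Bowen's theorem that these measures are Bernoulli.

\begin{cor}\label{cor:gibbs}
Gibbs measures of H\"older potentials on topologically mixing subshifts of finite type are finitarily Bernoulli. Two of them are finitarily isomorphic if and only if they have the same entropy.
\end{cor}

Much less regularity is enough. Suppose that $X$ is mixing in the ergodic-theoretic sense and that, for a single $g$, the ratio in the definition of $\psi(g)$ is bounded away from zero and infinity. Then $X$ is $\psi$-mixing \cite{Br}, so Theorem \ref{main} applies if $H(X_0)<\infty$. It also applies to totally ergodic matrix equilibrium states, which are $\psi$-mixing by \cite{M}.

\subsection{Continued fractions}
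Under the Gauss measure, the continued fraction digits form a stationary $\psi$-mixing sequence of entropy $\pi^2/(6\ln2)$ \cite{IK}. This number is smaller than $\ln11$. The digit $n$ has probability of order $n^{-2}$, so a single digit has finite entropy.

\begin{cor}
The two-sided continued fraction process is finitarily isomorphic to an i.i.d.\ process on eleven letters.
\end{cor}

\section{Classification of hyperbolic diffeomorphisms}\label{sec:anosov}
Let $\Gamma$ be a topologically mixing basic set of a $C^2$ Axiom A diffeomorphism $f$, and let $\mu$ be the equilibrium state of a H\"older function on $\Gamma$. We use the following facts from \cite[Ch.~3 and 4]{B}. There is a continuous surjection $\chi$ from a mixing subshift of finite type onto $\Gamma$ which intertwines the shift with $f$. The measure $\mu$ is the image of the Gibbs measure of a H\"older potential, and $\mu$-almost every point has exactly one preimage. A volume-preserving $C^2$ Anosov diffeomorphism of a compact connected manifold is of this form, with $\Gamma$ the whole manifold and $\mu$ the normalized volume.

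\begin{theorem}
Let $(\Gamma,f,\mu)$ and $(\Gamma',f',\mu')$ be two such systems with the same measure-theoretic entropy. Then there is a homeomorphism between invariant sets of full measure which conjugates $f$ to $f'$ and takes $\mu$ to $\mu'$. The same holds with the second system replaced by a Bernoulli shift of that entropy.
\end{theorem}
\begin{proof}
By compactness, $\chi^{-1}$ is continuous on the invariant set of points that have one preimage. So $\chi$ restricts to a homeomorphism between invariant sets of full measure, and so does the corresponding map $\chi'$. Compose $\chi^{-1}$, the isomorphism of Corollary \ref{cor:gibbs} and $\chi'$, restricting to invariant sets of full measure. For a Bernoulli shift, omit $\chi'$.
\end{proof}

The two manifolds need not be homeomorphic, or even of the same dimension.

\appendix
\section{Proof of Lemma \ref{lem:ent}}\label{app}
Write $X'=\pi_mX$. Each letter of $X'$ is a function of the letters of $X$ within distance $\ell_m$. Hence $X'$ is ergodic and $H(X_0')<\infty$.

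By Lemma \ref{lem:holes}(ii), the event that a given interval of length $a$ is an $m$-hole does not depend on the letters in that interval. On this event $X'$ is a function of the letters outside it. The event has probability $b>0$ by \eqref{copies}. By \eqref{atoms}, given $X'$, any filling of $r$ of its $m$-holes has conditional probability at most $\theta^r$. Therefore
\[
H(X_{[1-\ell_m,n+\ell_m]})\ge H(X'_{[1,n]})+H(X_{[1,n]}\mid X')\ge H(X'_{[1,n]})+(n-a)\,b\ln(1/\theta).
\]
Dividing by $n$ gives $h(X')<h$.

Let $E_m$ be the event that the origin lies in an $m$-hole. Then
\[
h-h(X')\le H(X_0\mid X_0')\le-\sum_{x\in\X}P(X_0=x,E_m)\ln P(X_0=x,E_m).
\]
By \eqref{copies}, $P(E_m)\to0$. The function $-z\ln z$ increases on $[0,1/e]$ and $H(X_0)<\infty$, so the sum tends to zero by dominated convergence.\qed

\end{document}
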